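\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\e}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}

\begin{document}

\title{On absolute continuity of stationary measures without transversality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\nu_t$ be the image of an ergodic measure of entropy $h$ under a non-degenerate analytic family of iterated function systems on the line, and let $\chi(t)$ be the Lyapunov exponent. We prove that $\nu_t$ is absolutely continuous for a.e.\ $t$ with $\chi(t)<h$. The maps may be nonlinear, and no transversality is assumed.

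We obtain the same sharp criterion for the Furstenberg measure of the Anderson--Bernoulli model, at every coupling and almost every energy. We also prove that the SRB measure of an analytic fat solenoid is absolutely continuous unless the attractor is a graph.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cA$ be a finite set, let $\Sigma=\cA^{\N}$, and let $\sigma$ be the left shift. Throughout, $\mu$ is an ergodic $\sigma$-invariant probability measure on $\Sigma$, and $h$ is its entropy.

Let $I$ be an open interval and $X$ a compact interval. An \emph{analytic family} consists of maps $g_a:I\times X\to X$, $a\in\cA$, which are real analytic near $I\times X$ and satisfy $0<|\partial_xg_a|<1$. Write $g_{a,t}=g_a(t,\cdot)$ and
\[
\pi_t(\om)=\lim_{n\to\infty}g_{\om_1,t}\circ\dots\circ g_{\om_n,t}(x),\qquad
\chi(t)=-\int\log|g_{\om_1,t}'(\pi_t(\sigma\om))|\,d\mu(\om).
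\]
Let $\nu_t$ be the image of $\mu$ under $\pi_t$. The family is \emph{non-degenerate} if $t\mapsto\pi_t(\om)-\pi_t(\om')$ does not vanish identically for any $\om\ne\om'$. The basic example is $g_{\pm,t}(x)=tx\pm1$.

\begin{theorem}\label{ifs}
Suppose the family is non-degenerate. Then for a.e.\ $t\in I$ the measure $\nu_t$ is exact dimensional, of dimension $\min\{1,h/\chi(t)\}$, and it is absolutely continuous if $\chi(t)<h$.
\end{theorem}

The threshold is sharp, since a measure of dimension less than one is singular. Let $s(t)$ be the supremum of $h/\chi(t)$ over all ergodic $\mu$, that is, the root of Bowen's equation. The set $\{s>1\}$ is a union of open sets of the form $\{\chi<h\}$, and countably many of them suffice. This gives:

\begin{corollary}
In a non-degenerate analytic family, the attractor $\pi_t(\Sigma)$ has positive length for a.e.\ $t$ with $s(t)>1$.
\end{corollary}

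Our second result needs no uniform contraction. Suppose $\cA\subset\R$, and define $H_\om$ on $\ell^2(\N)$ by
\[
(H_\om u)(n)=u(n+1)+u(n-1)+\om_nu(n),\qquad u(0)=0.
\]
Let $m_\om(z)=\langle\de_1,(H_\om-z)^{-1}\de_1\rangle$, and let $L(E)$ be the Lyapunov exponent of the transfer matrices $\left(\begin{smallmatrix}E-\om_n&-1\\1&0\end{smallmatrix}\right)$. Let $\nu_E$ be the law of $m_\om(E+i0)$. When $\mu$ is a product measure, $\nu_E$ is stationary for the maps $x\mapsto1/(a-E-x)$. It is then the Furstenberg measure of the transfer matrices.

\begin{theorem}\label{schr}
Suppose $h>0$. Then for a.e.\ $E\in\R$ the measure $\nu_E$ is an exact dimensional measure on $\R$, of dimension $\min\{1,h/(2L(E))\}$, and it is absolutely continuous if $2L(E)<h$.
\end{theorem}

In the Anderson--Bernoulli model with coupling $\lambda$, the $\om_n$ are independent and equal to $\pm\lambda$ with probability $1/2$. Thus $h=\log2$.

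\begin{corollary}\label{AB}
For every $0<\lambda\le0.06$, the Furstenberg measure of the Anderson--Bernoulli model is absolutely continuous for a.e.\ $E$ in the spectrum $[-2-\lambda,2+\lambda]$.
\end{corollary}

The last result has no exceptional parameters.

\begin{theorem}\label{sol}
Let $b\ge2$ be an integer, let $1/b<\gamma<1$, and let $\varphi:\R/\Z\to\R$ be real analytic. The SRB measure of the map $(x,y)\mapsto(bx,\gamma y+\varphi(x))$ on $(\R/\Z)\times\R$ is absolutely continuous, unless $\varphi(x)=u(bx)-\gamma u(x)$ for a real analytic $u:\R/\Z\to\R$.
\end{theorem}

In the excluded case the attractor is the graph of $u$.

\subsection{Background of the problems}
Solomyak \cite{So} proved that the law of $\sum\pm t^n$ is absolutely continuous for a.e.\ $t\in(1/2,1)$. His tool was transversality \cite{PoSi}, which asks that the functions $\pi_t(\om)-\pi_t(\om')$ have only simple zeros. Under this hypothesis Theorem \ref{ifs} is due to Simon, Solomyak and Urba\'nski \cite{SSU}; see also \cite{PeSc,BPS,BSSS}. Transversality is hard to check and often false. For $tx\pm1$ it fails when $t$ is close to $1$.

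Hochman \cite{Ho} showed that for the dimension of self-similar measures, non-degeneracy can replace transversality. His work has been extended to ergodic measures \cite{JR}, to M\"obius maps \cite{HS,ST} and to analytic maps \cite{Ra}. Absolute continuity without transversality was obtained for self-similar measures by Shmerkin \cite{Sh}, Shmerkin--Solomyak \cite{ShSo}, Saglietti--Shmerkin--Solomyak \cite{SSS} and K\"aenm\"aki--Orponen \cite{KO}. These proofs express the measure through convolutions, so they need affine maps and independent digits. To our knowledge the problem has remained open for nonlinear maps, and for general ergodic measures even in the family $tx\pm1$. Theorem \ref{ifs} settles it for almost every parameter. In the self-similar case, \cite{Ho,Sh,ShSo} give smaller exceptional sets than we do.

Regularity questions for the Anderson--Bernoulli model go back to Carmona, Klein and Martinelli \cite{CKM}. Bourgain \cite{B1} showed that inside the band the dimension of $\nu_E$ tends to $1$ as $\lambda\to0$. He later proved absolute continuity for a special class of small algebraic $\lambda$ \cite{B2}. The results of Hochman--Solomyak \cite{HS} and Kittle \cite{Ki} on Furstenberg measures also rest on Diophantine assumptions. Theorem \ref{schr} has no such assumption and is not perturbative. It concerns almost every energy, and we do not deduce absolute continuity of the density of states.

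Tsujii \cite{Ts} proved absolute continuity for fat solenoids with generic $\varphi$. For analytic $\varphi$, Ren \cite{Re} proved that the SRB measure has dimension $2$ unless the attractor is a graph. Theorem \ref{sol} upgrades this to absolute continuity.

\subsection{An overview of the method}
We use the idea with which Gan, Guo, Guth, Harris, Maldague and Wang \cite{GGGHMW} solved the restricted projection problem for planes. They split a sum of tubes by frequency. The low part is controlled by a dimension hypothesis and the high part by orthogonality. Where orthogonality fails, the frequencies lie near a cone, and decoupling recovers the loss. We need this for graphs of polynomials of large degree (Proposition \ref{poly}). What matters is that the critical dimension is $1$ for every degree.

Here is a sketch for $\pi_t(\om)=\sum\om_nt^n$, with fair signs and $t\in[t_0,t_1]\subset(1/2,1)$. If $\om$ and $\om'$ first differ at place $n$, then $\pi_t(\om)-\pi_t(\om')=t^ng(t)$, where $g$ lies in a compact family of nonzero analytic functions. The zeros of $g$ need not be simple, but by compactness their order is at most some $k$. Fix an interval of length $\de^\eta$. The probability that $\pi_t(\om')$ stays within $\de$ of a given function on this interval is then $O(\de^{s(1-k\eta)})$, where $s=\log2/\log(1/t_0)>1$. For small $\eta$ the exponent exceeds $1$. On the same interval every $\pi_t(\om)$ is within $O(\de^3)$ of a polynomial of degree about $3/\eta$. Proposition \ref{poly} now shows that the part of $\nu_t$ at frequency $\de^{-1}$ has average size $O(\de^c)$, which is summable over dyadic $\de$.

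Theorem \ref{jet} turns this into a statement about any random smooth function $f$. If the law of $(f(t),f'(t),\dots,f^{(k)}(t))$ has dimension greater than $1$, then the law of $f(t)$ is absolutely continuous, for almost every such $t$. For Theorem \ref{schr} we must show in addition that the formal Taylor series of $m_\om$ at one real energy determines the potential. We do this through a moment problem.

Proposition \ref{poly} is not new. It underlies the case of lines in the theorem of Gan, Guo and Wang \cite{GGW}, and is a case of the local smoothing estimates in \cite{CGY,Za}. For random polynomials of fixed degree, Theorem \ref{jet} corresponds to the projection theorems in \cite{GGW,Ha,JO,Za}. The approximation of smooth curves by polynomials of large degree comes from Zahl \cite{Za}, whose results contain the dimension statement for families with bounded order of tangency.

\medskip
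\noindent{\bf Notation.}
\begin{enumerate}
\item $A\lesssim B$ means $A\le CB$, where $C$ may depend on fixed parameters but not on the scale.
\item $\om|_n=(\om_1,\dots,\om_n)$, and $[\om|_n]$ is the corresponding cylinder.
\item For a formal power series $x=\sum x_i\tau^i\in\R[[\tau]]$, put $\|x\|_k=|x_0|+\dots+|x_k|$. Then $\|xy\|_k\le\|x\|_k\|y\|_k$.
\item $\phi$ is an even Schwartz function on $\R$ with $\widehat\phi=1$ on $[-1,1]$ and $\widehat\phi=0$ outside $[-2,2]$. We put $\phi_r(y)=r^{-1}\phi(y/r)$ and $\psi_r=\phi_r-\phi_{2r}$.
\end{enumerate}

\section{Proof of Theorem \ref{ifs}}

Let $(\Omega,\PP)$ be a probability space. For a measurable map $\xi:\Omega\to\R[[\tau]]$ define
\[
D_k(\om)=\liminf_{r\to0}\frac{\log\PP\{\om':\|\xi(\om')-\xi(\om)\|_k\le r\}}{\log r},\qquad D=\sup_{k\ge0}D_k.
\]
Thus $D_0$ is the lower local dimension of the law of the constant term. The Besicovitch differentiation theorem in $\R^{k+1}$ gives the following fact.
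\begin{equation}\label{restrict}
\text{Replacing $\PP$ by $\PP|_A$ does not change $D_k(\om)$ for a.e.\ $\om\in A$.}
\end{equation}

\begin{definition}
A measurable map $(t,\om)\mapsto\xi_t(\om)\in\R[[\tau]]$, defined a.e.\ on $I\times\Omega$, is \emph{almost smooth} if the following holds for each compact interval $I'\subset I$ and each $\e>0$. There is a measurable function $f(t,\om)$, smooth in $t$, such that $\xi_t(\om)=\sum_i\partial_t^if(t,\om)\tau^i/i!$ outside a subset of $I'\times\Omega$ of measure less than $\e$.
\end{definition}

All three theorems rest on the next one. We write $D_k(t,\om)$ and $D(t,\om)$ for the dimensions attached to $\xi_t$.

\begin{theorem}\label{jet}
Let $\xi_t$ be almost smooth, with constant term $f_t:\Omega\to\R$.
\begin{enumerate}
\item $D_0(t,\om)=\min\{1,D(t,\om)\}$ for a.e.\ $(t,\om)$.
\item For a.e.\ $t$, the image under $f_t$ of the restriction of $\PP$ to $\{\om:D(t,\om)>1\}$ is absolutely continuous.
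\end{enumerate}
\end{theorem}

\subsection{The dimension of the Taylor series}
We first deduce Theorem \ref{ifs} from Theorem \ref{jet}. The following lemma is in the spirit of the dimension formula of Feng and Hu \cite{FH}.

\begin{lemma}\label{decode}
Let $\xi:\Sigma\to\R[[\tau]]$ be measurable, with constant term $f$, and let $\chi>0$. Suppose that the following hold for $\om,\om'$ in a set of full $\mu$-measure.
\begin{enumerate}
\item[(a)] If $\xi(\om)=\xi(\om')$, then $\om_1=\om_1'$.
\item[(b)] For all $k$ and $\e>0$ there is a finite measurable function $C$ such that, whenever $\om|_n=\om'|_n$,
\begin{align*}
\|\xi(\sigma^n\om)-\xi(\sigma^n\om')\|_k&\le C_n(\om)C_n(\om')e^{(\chi+\e)n}\|\xi(\om)-\xi(\om')\|_k,\\
|f(\om)-f(\om')|&\le C(\om)C(\om')e^{-(\chi-\e)n},
\end{align*}
where $C_n(\om)=C(\om)(1+\|\xi(\sigma^n\om)\|_k)$.
\end{enumerate}
Then $D\ge h/\chi$ a.e., and the law of $f$ has upper local dimension at most $h/\chi$ a.e.
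\end{lemma}

\begin{proof}
Fix a small $\e>0$. By Lusin's theorem there is a compact set $K$ with $\mu(K)>1-\e$ on which (a) holds and every coefficient of $\xi$ is continuous. By compactness there are $k$ and $c>0$ such that
\begin{equation}\label{sep}
\|\xi(\om)-\xi(\om')\|_k\ge c\qquad\text{for }\om,\om'\in K,\ \om_1\ne\om_1'.
\end{equation}
Take $C$ from (b), and put $S_N(\om)=\{0\le n<N:\sigma^n\om\notin K\}$. Let $T_M$ be the set of $\om$ such that $C(\om)\le M$ and, for all $N\ge M$,
\[
\#S_N(\om)\le2\e N,\qquad\mu[\om|_N]\le e^{-(h-\e)N}.
\]
The Birkhoff and Shannon--McMillan--Breiman theorems give $\mu(T_M)\to1$.

Let $N\ge M$, and let $B$ be a $\|\cdot\|_k$-ball of diameter $c'e^{-(\chi+\e)N}$, where $c'M^2(1+\max_K\|\xi\|_k)^2<c$. Sort the sequences in $T_M\cap\xi^{-1}(B)$ into classes according to the set $S_N(\om)$ and the letters $\om_{n+1}$, $n\in S_N(\om)$. There are at most $e^{\e'N}$ classes, where $\e'\to0$ as $\e\to0$.

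Two sequences in one class agree in their first $N$ places. Indeed, suppose $\om|_n=\om'|_n$ with $n<N$. If $n\in S_N(\om)$, then $\om_{n+1}=\om'_{n+1}$ by the definition of the class. Otherwise $\sigma^n\om,\sigma^n\om'\in K$, and the same equality follows from (b) and \eqref{sep}. Hence
\[
\mu(T_M\cap\xi^{-1}(B))\le e^{-(h-\e-\e')N}.
\]
By \eqref{restrict}, $D_k\ge(h-\e-\e')/(\chi+\e)$ a.e.\ on $T_M$. Let $M\to\infty$ and then $\e\to0$.

For the upper bound, martingale convergence and the Shannon--McMillan--Breiman theorem give $\mu(T_M\cap[\om|_n])=e^{-hn+o(n)}$ for a.e.\ $\om\in T_M$. By (b), $f$ maps this set into the ball of radius $M^2e^{-(\chi-\e)n}$ about $f(\om)$. So the upper local dimension is at most $h/(\chi-\e)$.
\end{proof}

Combining the lemma with Theorem \ref{jet}, we obtain:

\begin{corollary}\label{crit}
Let $\xi_t$ be almost smooth on $I\times\Sigma$. Suppose that for a.e.\ $t$ it satisfies \textup{(a)} and \textup{(b)} with $\chi=\chi(t)$. Then for a.e.\ $t$ the law of $f_t$ is exact dimensional, of dimension $\min\{1,h/\chi(t)\}$, and it is absolutely continuous if $\chi(t)<h$.
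\end{corollary}

\begin{proof}[Proof that Theorem \ref{jet} implies Theorem \ref{ifs}]
Fix $t\in I$. Let $X'$ be a thin convex complex neighbourhood of $X$, of constant width. For small complex $\tau$, the maps $g_{a,t+\tau}$ send $X'$ into itself and contract it by a fixed factor $\theta<1$. So the functions $\tau\mapsto\pi_{t+\tau}(\om)$ are holomorphic and uniformly bounded on a disc independent of $\om$. Let $\xi_t(\om)$ be their Taylor series. Non-degeneracy and the identity theorem give (a).

Suppose $\om|_n=\om'|_n$. Put $x_j(\tau)=\pi_{t+\tau}(\sigma^j\om)$ and $x_j'(\tau)=\pi_{t+\tau}(\sigma^j\om')$. For $0\le j<n$ we have $x_j-x_j'=u_j\,(x_{j+1}-x_{j+1}')$, where
\[
u_j(\tau)=\int_0^1g'_{\om_{j+1},t+\tau}\big(vx_{j+1}(\tau)+(1-v)x'_{j+1}(\tau)\big)\,dv.
\]
The numbers $|u_j(0)|$ are bounded below. On a small disc $|\tau|\le\rho$ we have $u_j(\tau)=u_j(0)+O(\rho)$. Also $|x_{j+1}(0)-x'_{j+1}(0)|\lesssim\theta^{n-j}$. Therefore
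\[
\log|u_j(\tau)|=\log|g'_{\om_{j+1},t}(\pi_t(\sigma^{j+1}\om))|+O(\rho+\theta^{n-j}).
\]
By Birkhoff's theorem, for a.e.\ $\om$ and uniformly in $\om'$ and $|\tau|\le\rho$,
\[
\log\Big|\prod_{j<n}u_j(\tau)\Big|=-\chi(t)n+O(\rho n)+o(n).
\]
Choose $\rho$ small in terms of $\e$. Cauchy's estimates for $\prod u_j^{-1}$ give the first inequality in (b), and $\tau=0$ gives the second. Now apply Corollary \ref{crit}.
\end{proof}

The argument tolerates a neutral fixed point. Lyons \cite{Ly} studied the system
\[
g_{a,t}(x)=\frac{x+at}{1+x+at},\qquad a\in\{0,1\},\quad t>0,
\]
on $[0,1]$, with the uniform Bernoulli measure. He proved that $\nu_t$ is singular when $t>t_c$, where $t_c\approx0.2688$ solves $\chi(t_c)=\log2$. Absolute continuity for a.e.\ $t\in(0.215,t_c)$ is proved in \cite{SSU}.

\begin{proposition}
Lyons's measure $\nu_t$ is absolutely continuous for a.e.\ $t\in(0,t_c)$.
\end{proposition}

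\begin{proof}
For $\operatorname{Re}t>0$ the maps preserve the disc $|x-\frac12|\le\frac12$. By Vitali's theorem the convergent continued fractions $\pi_t(\om)$ extend to uniformly bounded holomorphic functions on this half-plane. For $t>1$ we have $\pi_t(\om)>\frac12$ if and only if $\om_1=1$, which gives (a). In the notation above, $u_j=(1-x_j)(1-x_j')$, and $1-x_j(0)\ge1/(2+t)$. So $\log|1-x_j(\tau)|=\log(1-x_j(0))+O(\rho)$. Birkhoff's theorem, applied to $\om$ and to $\om'$, gives (b) with $\chi(t)=-2\int\log(1-\pi_t)\,d\mu$. This function is strictly increasing, so Corollary \ref{crit} applies on $(0,t_c)$.
\end{proof}

\subsection{Reduction to polynomials}
For $a\in\R^{d+1}$ put $p_a(v)=a_0+a_1v+\dots+a_dv^d$.

\begin{proposition}\label{poly}
Let $d\ge2$, $p=d(d+1)$ and $q=p/(p-1)$. Let $\kappa$ be a measure of mass at most $1$ on $B(0,R)\subset\R^{d+1}$, and let $\kappa_v$ be its image under $a\mapsto p_a(v)$. For $0<r\le1$ and $\e>0$,
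\[
\|\kappa_v*\psi_r(y)\|_{L^q_{v,y}([0,1]\times\R)}\lesssim_{d,R,\e}r^{-\e}\Big(r^{-1}\sup_a\kappa(B(a,r))\Big)^{1/p}.
\]
\end{proposition}

\begin{proof}[Proof that Proposition \ref{poly} implies Theorem \ref{jet}]
By \eqref{restrict}, two series which agree on a set have the same $D_k$ a.e.\ on that set. We may therefore assume that $\xi_t(\om)$ is the Taylor series of a function $f(t,\om)$ which is smooth in $t$. We may also assume that $t$ ranges over $[0,1]$.

Fix $k\ge0$, $s>0$ and $d\ge\max\{k,2\}$, and put $\eta=3/(d+1)$. For $M\ge1$ let $G$ be the set of $(t,\om)$ such that $\|f(\cdot,\om)\|_{C^{d+1}[0,1]}\le M$ and
\begin{equation}\label{frost}
\PP\{\om':\|\xi_t(\om')-\xi_t(\om)\|_k\le r\}\le Mr^s\qquad\text{for all }r>0.
\end{equation}
As $M\to\infty$ these sets cover $\{D_k>s\}$.

Let $\de=2^{-n}$, and divide $[0,1]$ into dyadic intervals $J$ of length $\ell\in(\de^\eta/2,\de^\eta]$. Define
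\[
A_J=\big\{\om:|\{t\in J:(t,\om)\in G\}|>0\big\},\qquad G^n=\bigcup_JJ\times A_J.
\]
The sets $G^n$ decrease to a set $G^\infty$, which contains $G$ up to a null set. For $n\le\infty$, let $\nu^n_t$ be the image under $f_t$ of the restriction of $\PP$ to $\{\om:(t,\om)\in G^n\}$. We claim that
\begin{equation}\label{single}
\|\nu_t^n*\psi_r\|_{L^q([0,1]\times\R)}\lesssim\de^{-\e}\big(\de^{-\eta ks}r^{s-1}\big)^{1/p}+\de\qquad(\de\le r\le1).
\end{equation}

Fix $J=[t_J,t_J+\ell)$. For $\om\in A_J$ let $p_{a(\om)}$ be the Taylor polynomial of degree $d$ of $v\mapsto f(t_J+\ell v,\om)$ at $0$. Then $|a(\om)|\lesssim1$, and
\begin{equation}\label{taylor}
\big|\ell^i\partial_t^if(t_J+\ell v,\om)-p^{(i)}_{a(\om)}(v)\big|\lesssim\ell^{d+1}\le\de^3\qquad(0\le v\le1,\ i\le d).
\end{equation}
Let $\kappa$ be the image of $\PP|_{A_J}$ under $\om\mapsto a(\om)$. If $\om,\om'\in A_J$ and $|a(\om)-a(\om')|\le2r$, then \eqref{taylor} gives $\|\xi_t(\om)-\xi_t(\om')\|_k\lesssim r\ell^{-k}$ for every $t\in J$. Choose $t\in J$ with $(t,\om)\in G$ and use \eqref{frost}. This shows that
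\[
\sup_a\kappa(B(a,r))\lesssim\de^{-\eta ks}r^s.
\]
By \eqref{taylor} and the bound $\|\psi_r'\|_q\lesssim\de^{-2}$, we also have
\[
\|(\nu^n_{t_J+\ell v}-\kappa_v)*\psi_r\|_q\lesssim\de.
\]
Apply Proposition \ref{poly} on each $J$ and sum the $q$-th powers. This proves \eqref{single}.

\medskip
\noindent\fbox{Case 1: $s>1$}

Choose $d$ so large that $\eta ks<s-1$, and then $\e$ small. The measures $\nu_t^n$ are supported in $[-M,M]$, and $\psi_\de$ decays rapidly. So \eqref{single} and H\"older's inequality give $\|\nu^n_t*\psi_{2^{-n}}\|_{L^1([0,1]\times\R)}\lesssim2^{-cn}$ for some $c>0$. Put $U_n(t,\cdot)=\nu^n_t*\phi_{2^{-n}}$. Then
\[
U_n-U_{n-1}=\nu_t^n*\psi_{2^{-n}}-(\nu_t^{n-1}-\nu_t^n)*\phi_{2^{1-n}}.
\]
The last term has $L^1$ norm at most a constant times the measure of $G^{n-1}\setminus G^n$. These sets are disjoint, so $\sum_n\|U_n-U_{n-1}\|_1<\infty$. Thus $U_n(t,\cdot)$ converges in $L^1(\R)$ for a.e.\ $t$. Its weak limit is $\nu_t^\infty$, which is therefore absolutely continuous. Countably many sets $G$ with $s>1$ cover $\{D>1\}$, and (2) follows.

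\medskip
\noindent\fbox{Case 2: $s\le1$}

Since $\phi_\de=\phi_1+\sum_r\psi_r$, with $r$ dyadic and $\de\le r\le1/2$, we get
\[
\|\nu_t^n*\phi_\de\|_{L^q([0,1]\times\R)}\lesssim\de^{(s-1-\eta ks)/p-2\e}.
\]
Take a Schwartz function $\Phi\ge0$ with $\Phi\ge1$ on $[-2,2]$ and $\widehat\Phi$ supported in $[-1,1]$. Put $\Phi_\de=\de^{-1}\Phi(\cdot/\de)$. Since $\Phi_\de=\Phi_\de*\phi_\de$ and $\nu_t^\infty\le\nu_t^n$, the same bound holds for $\nu_t^\infty*\Phi_\de$. Using $q/p=q-1$, we find
\[
\int_0^1\!\!\int\nu_t^\infty(B(y,\de))^{q-1}\,d\nu_t^\infty(y)\,dt
\lesssim\de^{q-1}\|\nu_t^\infty*\Phi_\de\|_q^q\lesssim\de^{(q-1)s(1-\eta k)-2q\e}.
\]
The Borel--Cantelli lemma and \eqref{restrict} give $D_0\ge s(1-\eta k)$ a.e.\ on $G$. Let $M\to\infty$ and then $d\to\infty$, and vary $k$ and rational $s\le 1$. We obtain $D_0\ge\min\{1,D\}$ a.e. The reverse inequality holds because $D_0\le D$, and $D_0\le1$ a.e.
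\end{proof}

\subsection{Proof of Proposition \ref{poly}}
Put $\Gamma_j(v)=(1,v,\dots,v^j)$. We use the decoupling theorem of Bourgain, Demeter and Guth \cite{BDG} in its conical form, which is proved in \cite{BGHS}.

\begin{theorem}[\cite{BDG,BGHS}]\label{dec}
Let $j\ge1$, $p\ge j(j+1)$, $C\ge1$ and $0<\theta\le1$. For each $u\in\theta\Z\cap[0,1]$, let $F_u:\R^{j+1}\to\mathbb C$ have Fourier support in
\[
\Theta_u=\Big\{\sum_{i=0}^jc_i\Gamma_j^{(i)}(u):C^{-1}\le|c_0|\le C,\ |c_i|\le C\theta^i\text{ for }i\ge1\Big\}.
\]
Then
\[
\Big\|\sum_uF_u\Big\|_p\lesssim_{j,p,C,\e}\theta^{-1+\frac1p+\frac{j(j+1)}{2p}-\e}\Big(\sum_u\|F_u\|_p^p\Big)^{1/p}.
\]
\end{theorem}

For $j=1$ this is $L^2$ orthogonality interpolated with the triangle inequality, as in the high case of \cite{GGGHMW}. For $j=2$ it is the cone inequality of their middle case. We will use every $j\le d$.

\begin{proof}[Proof of Proposition \ref{poly}]
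We may assume that $r$ is small. Let $w(v,y)$ be a test function with $\|w\|_p=1$, and put $w_r(v,\cdot)=w(v,\cdot)*\psi_r$. Choose a Schwartz function $\Psi$ on $\R^{d+1}$ with $|\Psi|\ge1$ on $B(0,R)$ and $\widehat\Psi$ supported in the unit ball. For an interval $J\subset[0,1]$ define
\[
F_J(a)=\Psi(a)\int_Jw_r(v,p_a(v))\,dv,\qquad F=F_{[0,1]}.
\]
Since $p_a(v)=a\cdot\Gamma_d(v)$, the function $\widehat{F_J}$ is supported in the $1$-neighbourhood of
\[
\{\zeta\Gamma_d(v):v\in J,\ 1/2\le r|\zeta|\le2\}.
\]
In particular $\widehat F$ is supported in a ball of radius $O(r^{-1})$. The pairing of $w$ with $\kappa_v*\psi_r$ is therefore at most
\[
\Big(\int|F|^p\,d\kappa\Big)^{1/p}\lesssim\Big(r^{-d-1}\sup_a\kappa(B(a,r))\Big)^{1/p}\|F\|_p.
\]
It remains to prove that $\|F\|_p\lesssim r^{d/p-\e}$.

Put $\ell_{d+1}=1$. For $1\le j\le d$ let $\ell_j$ be the dyadic number in $(r^{1/j}/2,r^{1/j}]$, and put $\theta_j=\ell_j/\ell_{j+1}$. Let $J$ be a dyadic interval of length $\ell_{j+1}$ with left endpoint $u$. There is a surjective linear map $\Lambda:\R^{d+1}\to\R^{j+1}$ such that
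\[
\Lambda\Gamma_d(u+\ell_{j+1}v)=r\,\Gamma_j(v)\qquad\text{for all }v.
\]
By the binomial theorem, $\|\Lambda\|\lesssim r\ell_{j+1}^{-j}\sim\theta_j^j$. Let $J'\subset J$ be dyadic of length $\ell_j$, with left endpoint $u+\ell_{j+1}u'$. Taylor's formula at $u'$ shows that $\Lambda$ maps the support of $\widehat{F_{J'}}$ into the box $\Theta_{u'}$ with $\theta=\theta_j$. Apply Theorem \ref{dec} on each translate of the range of the transpose of $\Lambda$, and integrate over the translates. This gives
\begin{equation}\label{step}
\|F_J\|_p\lesssim\theta_j^{-1+\frac1p+\frac{j(j+1)}{2p}-\e}\Big(\sum_{J'\subset J}\|F_{J'}\|_p^p\Big)^{1/p}.
\end{equation}

At the finest scale we use H\"older's inequality in $v$ and integrate first in $a_0$:
\[
\sum_{|J|=\ell_1}\|F_J\|_p^p\lesssim\ell_1^{p-1}\|w_r\|_p^p\lesssim\ell_1^{p-1}.
\]
Now apply \eqref{step} for $j=d,d-1,\dots,1$. We have $\prod_j\theta_j=\ell_1$. Also $\theta_j^{j(j+1)}\sim r$ for $j<d$, while $\theta_d^{d(d+1)}\sim r^{d+1}$. Hence
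\[
\|F\|_p\lesssim r^{-\e}\prod_{j=1}^d\theta_j^{\frac{j(j+1)}{2p}}\sim r^{\frac{(d-1)+(d+1)}{2p}-\e}=r^{d/p-\e}.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{schr}}

Let $\rho_\om$ be the spectral measure of $H_\om$ and $\de_1$, so that $m_\om(z)=\int(x-z)^{-1}d\rho_\om(x)$. We have the standard identities
\begin{equation}\label{riccati}
m_\om(z)\big(\om_1-z-m_{\sigma\om}(z)\big)=1,\qquad\int x\,d\rho_\om(x)=\om_1.
\end{equation}
Define polynomials by $P_{-1}=0$, $P_0=1$ and $P_n(z)=(z-\om_n)P_{n-1}(z)-P_{n-2}(z)$. They are orthonormal in $L^2(\rho_\om)$. Moreover $P_n$ is the characteristic polynomial of the restriction of $H_\om$ to $\{1,\dots,n\}$, so its zeros are real.

Let $d_n(E)$ be the distance from $E$ to the zeros of $P_n$. Then
\begin{equation}\label{weak}
|\{E:d_n(E)\le r\}|\le2nr.
\end{equation}
In particular, for a.e.\ $E$ we have $d_n(E)\ge n^{-3}$ for all large $n$.

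Kotani \cite{Ko} proved that $L(E)>0$ a.e.\ for every non-periodic ergodic potential with finitely many values. This applies because $h>0$. By Oseledets' theorem, for a.e.\ $(E,\om)$ every nonzero solution of the difference equation has exponent $L(E)$ or $-L(E)$. The solution $(P_n(E))$ can decay only if $E$ is one of the countably many eigenvalues of $H_\om$. Also $|P_{n-1}(E)/P_n(E)|\le1/d_n(E)$ by Cramer's rule. Therefore
\begin{equation}\label{growth}
\frac1n\log|P_n(E)|\to L(E)>0\qquad\text{for a.e.\ }(E,\om).
\end{equation}

\subsection{A moment problem}
Put $M_k(E,\om)=\int|x-E|^{-k}\,d\rho_\om(x)$. The next lemma is a form of the classical principle, due to Beurling and Gonchar, that exponentially fast rational approximation forces quasi-analyticity.

\begin{lemma}\label{carleman}
For a.e.\ $(E,\om)$, all the $M_k$ are finite and $\sum_kM_{2k}^{-1/(2k)}=\infty$.
\end{lemma}

\begin{proof}
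Fix $\om$, and fix $c,R>0$ and $l_0\in\N$. By \eqref{growth} it is enough to consider the set $\mathcal E$ of $E\in[-R,R]$ such that $|P_n(E)|\ge e^{2cn}$ for all $n\ge2^{l_0}$.

Let $E\in\mathcal E$, let $n=2^l$ with $l\ge l_0$, and put $r_l=(1-e^{-c})d_n(E)$. If $|x-E|\le r_l$, then $|x-z|\ge e^{-c}|E-z|$ for each zero $z$ of $P_n$. So $|P_n(x)|\ge e^{cn}$. Since $\int P_n^2\,d\rho_\om=1$, this gives $\rho_\om(B(E,r_l))\le e^{-2c2^l}$. Sorting the points $x$ by the first $l$ for which $|x-E|>r_l$, we get
\[
M_k\le r_{l_0}^{-k}+\sum_{l\ge l_0}e^{-2c2^l}r_{l+1}^{-k}.
\]
By \eqref{weak}, $\int_{-R}^Rd_n^{-1/2}\,dE\lesssim n^{1/2}$. Hence, uniformly in $k\ge1$,
\[
\int_{\mathcal E}M_k^{1/(2k)}\,dE\lesssim1+\sum_le^{-c2^l/k}\,2^{l/2}\lesssim k^{1/2}.
\]
So every $M_k$ is finite a.e.\ on $\mathcal E$, and $Y_k=k^{-1/2}M_{2k}^{1/(4k)}$ satisfies $\int_{\mathcal E}Y_k\lesssim1$. By Fatou's lemma, for a.e.\ $E\in\mathcal E$ we have $\sum_{k\le N}Y_k/k\lesssim_E\log N$ for infinitely many $N$. H\"older's inequality gives
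\[
\sum_{k\le N}\frac1k\le\Big(\sum_{k\le N}\frac{Y_k}k\Big)^{2/3}\Big(\sum_{k\le N}\frac1{kY_k^2}\Big)^{1/3}.
\]
Thus $\sum_kM_{2k}^{-1/(2k)}=\sum_kk^{-1}Y_k^{-2}$ diverges.
\end{proof}

We can now define, for a.e.\ $(E,\om)$,
\[
\xi_E(\om)=\sum_{k\ge0}\tau^k\int(x-E)^{-k-1}\,d\rho_\om(x).
\]
This is the asymptotic expansion of $m_\om(E+\tau)$ as $\tau\to0$ along the imaginary axis. Its constant term is the real number $m_\om(E+i0)$.

\begin{lemma}\label{smooth}
The map $\xi_E$ is almost smooth.
\end{lemma}

\begin{proof}
Given $I'$ and $\e$, choose constants $C_k$ so that the set
\[
Z=\{(E,\om)\in I'\times\Sigma:M_k(E,\om)\le C_k\text{ for all }k\}
\]
has a complement of measure less than $\e$. The measure $\rho_\om$ depends weakly continuously on $\om$, so each $M_k$ is lower semicontinuous and $Z$ is compact.

If the section $Z_\om$ is empty, put $f(\cdot,\om)=0$. Otherwise let $\Delta(x)=\min\{1,\operatorname{dist}(x,Z_\om)\}$. Cover $Z_\om$ by $O(1/r)$ intervals of radius $r<1$ centred in $Z_\om$. This shows that $\rho_\om\{\Delta\le r\}\lesssim_kr^{k-1}$ for every $k$. So all negative powers of $\Delta$ are $\rho_\om$-integrable. Let $\vartheta$ be smooth, equal to $0$ near the origin and to $1$ outside $[-\frac12,\frac12]$. Define
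\[
f(E,\om)=\int\vartheta\Big(\frac{x-E}{\Delta(x)}\Big)\frac{d\rho_\om(x)}{x-E}.
\]
The $k$-th derivative of the integrand in $E$ is $O_k(\Delta(x)^{-k-1})$, so $f$ is smooth in $E$. If $E\in Z_\om$, then for each $x$ the cutoff equals $1$ near $E$. Hence the Taylor series of $f$ at $E$ is $\xi_E(\om)$.
\end{proof}

\subsection{Proof of Theorem \ref{schr}: decoding the potential}
By Corollary \ref{crit} and Lemma \ref{smooth}, it suffices to check (a) and (b) for a.e.\ $E$, with $\chi=2L(E)$. Write $\xi=\xi_E$ and $z=E+\tau$.

The coefficients of $\xi(\om)$ are the moments of the image of $\rho_\om$ under $x\mapsto1/(x-E)$. Carleman's theorem \cite{Ak} states that a probability measure on $\R$ is determined by its moments $s_k$ if $\sum s_{2k}^{-1/(2k)}=\infty$. So by Lemma \ref{carleman}, $\xi(\om)$ determines $\rho_\om$. By \eqref{riccati} it determines $\om_1$. This is (a).

Passing to asymptotic expansions in \eqref{riccati} gives $\xi(\om)^{-1}=\om_1-z-\xi(\sigma\om)$ in $\R[[\tau]]$. By induction,
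\[
W_n(\om):=\prod_{j<n}\xi(\sigma^j\om)^{-1}=(-1)^n\big(P_n(z)+\xi(\sigma^n\om)P_{n-1}(z)\big).
\]
If $\om|_n=\om'|_n$, the same recursion gives
\[
\xi(\sigma^n\om)-\xi(\sigma^n\om')=W_n(\om)W_n(\om')\big(\xi(\om)-\xi(\om')\big).
\]
Factoring $P_n$ and using \eqref{growth}, we see that
\[
\|P_n(E+\tau)\|_k\le|P_n(E)|\,(1+n/d_n(E))^k\le e^{L(E)n+o(n)}.
\]
This proves the first inequality in (b).

For the second, put $u_n=\int P_n(x)(x-E)^{-1}d\rho_\om(x)$. Since $M_2<\infty$, Bessel's inequality gives $(u_n)\in\ell^2$. For $n\ge1$ this sequence satisfies $u_{n+1}+u_{n-1}=(E-\om_{n+1})u_n$. Hence $|u_n|\le e^{-L(E)n+o(n)}$. We also have
\[
m_\om(E+i0)+\frac{Q_n(E)}{P_n(E)}=\frac{u_n}{P_n(E)},\qquad Q_n(E)=\int\frac{P_n(x)-P_n(E)}{x-E}\,d\rho_\om(x).
\]
The polynomial $Q_n$ obeys the recurrence for $P_n$ with $Q_0=0$ and $Q_1=1$, so it depends only on $\om|_n$. By \eqref{growth}, $m_\om(E+i0)$ is therefore within $e^{-2L(E)n+o(n)}$ of a function of $\om|_n$. This completes (b) and proves the theorem. \qed

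\begin{proof}[Proof of Corollary \ref{AB}]
If $|E|\le2+\lambda$, write $E-\om_n=2\cos\theta+w_n$ with $\theta$ real and $|w_n|\le2\lambda$. Let $U_n=\sin((n+1)\theta)/\sin\theta$, so that $|U_n|\le n+1$. Variation of constants gives
\[
P_n(E)=U_n+\sum_{j=1}^nU_{n-j}w_jP_{j-1}(E).
\]
By induction, $|P_n(E)|$ is at most the solution with $\theta=0$ and $w_j\equiv2\lambda$. So \eqref{growth} gives $L(E)\le\operatorname{arccosh}(1+\lambda)$ for a.e.\ such $E$. This is less than $\frac12\log2$ when $\lambda<3/(2\sqrt2)-1=0.0606\ldots$.
\end{proof}

\section{Proof of Theorem \ref{sol}}

Let $\mu$ be the uniform Bernoulli measure on $\Sigma=\{0,\dots,b-1\}^{\N}$. For $x\in\R$ put
\[
z_n=\om_1+\om_2b+\dots+\om_nb^{n-1},\qquad x_n=\frac{x+z_n}{b^n},\qquad S(x,\om)=\sum_{n\ge1}\gamma^{n-1}\varphi(x_n).
\]
The SRB measure is the law of $(x,S(x,\om))$ with $x$ uniform in $[0,1]$; see \cite{Ts}. The function $S$ is holomorphic in $x$ on a fixed strip and continuous in $\om$. Let $\xi_x(\om)$ be its Taylor series at $x$, and let $\nu_x$ be the law of $S(x,\cdot)$. We must show that $\nu_x$ is absolutely continuous for a.e.\ $x$.

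The following dichotomy is due to Gao and Shen \cite{GS}. We include a proof.

\begin{lemma}
If $\varphi$ is not of the form $u(bx)-\gamma u(x)$ with $u$ analytic and periodic, then $S(\cdot,\om)\not\equiv S(\cdot,\om')$ whenever $\om\ne\om'$.
\end{lemma}

\begin{proof}
Extend $\widehat\varphi$ by zero off $\Z$. For $\zeta\in\Z[1/b]$ put $c(\zeta)=\sum_{n\ge1}\gamma^{n-1}\widehat\varphi(b^n\zeta)$. Let $e_\zeta(\om)$ be the common value of $e^{2\pi i\zeta z_n}$ for large $n$. Then
\[
S(x,\om)=\sum_\zeta c(\zeta)e_\zeta(\om)e^{2\pi i\zeta x},
\]
and the series converges absolutely. If $c$ vanishes off $\Z$, then $S(x,\om)=u(x)$ is periodic and independent of $\om$. In that case $u(bx)=\varphi(x)+\gamma u(x)$.

So $c(\zeta)\ne0$ for some $\zeta=l/b^{n_0}\notin\Z$. Then $c(\zeta/b^n)=\gamma^nc(\zeta)\ne0$ for all $n\ge0$. If $S(\cdot,\om)\equiv S(\cdot,\om')$, comparing coefficients shows that $b^n$ divides $l(z_n-z_n')$ for all $n\ge n_0$. The $b$-adic integers are torsion free, so $\om=\om'$.
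\end{proof}

By the lemma and compactness, there are $k\ge1$ and $c>0$ such that $\|\xi_x(\om)-\xi_x(\om')\|_k\ge c$ whenever $x\in[0,1]$ and $\om_1\ne\om'_1$. If $\om|_n=\om'|_n$, then
\begin{equation}\label{scale}
S(x,\om)-S(x,\om')=\gamma^n\big(S(x_n,\sigma^n\om)-S(x_n,\sigma^n\om')\big).
\end{equation}
So if the two sequences first differ at place $n+1$, then $\|\xi_x(\om)-\xi_x(\om')\|_k\ge c(\gamma b^{-k})^n$. Define $\theta\in(0,1)$ by $(\gamma b^{-k})^\theta=\gamma$. It follows that $\|\xi_x(\om)-\xi_x(\om')\|_k<c\gamma^N$ forces $\om|_n=\om'|_n$ for every $n\le\theta N$. For such $n$, \eqref{scale} gives
\begin{equation}\label{mass}
\mu\{\om':\|\xi_x(\om')-\xi_x(\om)\|_k<c\gamma^N\}\le b^{-n}\,\nu_{x_n}\big(B(S(x_n,\sigma^n\om),c\gamma^{N-n})\big).
\end{equation}

We finish with a self-improvement argument of the kind introduced by Ledrappier \cite{Le}. Let $\alpha\in[0,1]$ be the essential supremum of $D_0$, and let $\alpha'<\alpha$. For large $M$, the set of $(x,\om)$ such that
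\[
\nu_x(B(S(x,\om),r))\le Mr^{\alpha'}\qquad\text{for all }0<r\le c
\]
has positive measure. The map $(x,\om)\mapsto(x_1,\sigma\om)$ is a two-sided Bernoulli shift. By Birkhoff's theorem, for large $N$ almost every orbit visits this set at a time $n\le\theta N$ with $n=\theta N-o(N)$. Use this $n$ in \eqref{mass}, and let $\alpha'\to\alpha$. We obtain
\[
D_k\ge\theta\beta+(1-\theta)\alpha\quad\text{a.e.},\qquad\text{where }\beta=\frac{\log b}{\log(1/\gamma)}>1.
\]
The right side is larger than $\alpha$, so part (1) of Theorem \ref{jet} forces $\alpha=1$. Then $D_k>1$ a.e., and part (2) shows that $\nu_x$ is absolutely continuous for a.e.\ $x$. \qed

\end{document}
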